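# The Kosterlitz–Thouless phase for random permutations of the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a random permutation $\sigma$ of a finite subset of $\mathbb Z^2$, chosen with probability proportional to $\exp\{-\alpha\sum_x|\sigma(x)-x|^2\}$. We prove that for small $\alpha$ the model is in a Kosterlitz–Thouless phase, as predicted by Betz. The probability that two points lie on one cycle is bounded above and below by negative powers of their distance. The expected fraction of points on cycles longer than $K$ is bounded above and below by negative powers of $K$. The exponent in the lower bounds is $O(\alpha)$. The upper bounds hold for every $\alpha>0$, so infinite cycles never have positive density in the plane. The proofs use two integral representations of the permanent and a multiscale procedure for comparing two phases from noisy data.

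## 1. Introduction

Let $\alpha>0$, let $\Lambda\subset\mathbb Z^2$ be finite, and let $A_\Lambda$ be the $\Lambda\times\Lambda$ matrix with entries
$$a(x,y)=\exp\{-\alpha|x-y|^2\}.$$
The *spatial random permutation* of $\Lambda$ has the distribution
$$\mathbf P_\Lambda(\sigma)=\frac1{\operatorname{per}A_\Lambda}\prod_{x\in\Lambda}a(x,\sigma(x)),$$
where $\operatorname{per}$ is the permanent. We write $x\sim y$ if $x$ and $y$ lie on one cycle, and $\ell_x$ for the length of the cycle through $x$. Let
$$\nu_\Lambda(K)=\frac1{|\Lambda|}\sum_{x\in\Lambda}\mathbf P_\Lambda\{\ell_x>K\}.$$

The model comes from the work of Feynman [Fe53] and Kikuchi [Ki54] on liquid helium. For large $\alpha$, the function $\nu_\Lambda(K)$ decays exponentially [G+07], [BU09]. Simulations led to two predictions for the plane. The first is that long cycles have vanishing density at every $\alpha$; see [G+07], [Be14], [A+19]. The second, due to Betz [Be14], is that there is nevertheless a phase transition, of Kosterlitz–Thouless type: for small $\alpha$ the decay is algebraic. To our knowledge, neither had been proved.

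We prove both. For small $\alpha$ and in large squares we obtain, up to factors depending on $\alpha$,
$$|x-y|^{-\gamma\alpha}\ \lesssim\ \mathbf P_\Lambda\{x\sim y\}\ \lesssim\ |x-y|^{-\kappa},\qquad K^{-\gamma\alpha}\ \lesssim\ \nu_\Lambda(K)\ \lesssim\ K^{-\kappa}.$$
Here $\gamma$ is an absolute constant and $\kappa=\kappa(\alpha)>0$. The upper bounds hold for all $\alpha$ and $\Lambda$. Precise statements are in Section 3.

We do not prove that a single critical value separates the exponential and algebraic regimes. We work with subsets of $\mathbb Z^2$, whereas the simulations in [Be14] use tori.

### (1.1) An outline of the argument

The lower bound resembles the method of Barvinok, Luria, Samorodnitsky and Yong [B+08] for counting contingency tables. They write the count as an integral of the permanent of a random matrix. The normalized integrand is a probability density, and it is a mixture of product densities, one for each table. They then show that the difficult factor in the integrand varies little with respect to this density. Crude estimates of partition functions suffice to control the exceptional matrices.

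Here $\operatorname{per}A_\Lambda$ is an integral of the squared permanent of a matrix built from a cloud of points in $\mathbb R^2$. The integrand is again a mixture of product densities: given $\sigma$, the cloud consists of independent Gaussian points centered at the midpoints of the jumps. The probability of $x\sim y$ measures how much the permanent changes when two rows of the matrix are moved from $x$ to $y$.

It therefore suffices to show that a cloud with two extra points near $x$ is hard to tell from a cloud with two extra points near $y$. Crude permanent estimates show that the cloud is dense outside a sparse set of cells.

The upper bound uses a second integral, over a complex Gaussian field, together with a diagonal scaling of $A_\Lambda^{-1}$.

### (1.2) A synchronization problem

A Fourier transform turns the comparison of the two clouds into the following problem. Each vertex of $\mathbb Z^2$ carries an unknown phase in $\mathbb R/\mathbb Z$. On each edge we observe the difference of the phases plus a small noise. We must estimate the phase difference between two vertices at distance $r$.

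If the data were real numbers, averaging over paths would give an error of variance $O(\alpha\ln r)$. Reduction modulo 1 creates vortices, which spoil the average. We detect and cancel the vortices scale by scale, and obtain an estimate whose correlation with the truth is at least of order $r^{-O(\alpha)}$ (Theorem 4.4).

### (1.3) Comparisons with the literature

In dimension one, cycles are finite [BR15], and quantitative localization is proved in [DH26]. If the positions of the points are averaged along with the permutation, the model becomes solvable in every dimension [BU09], [EP19]. Those methods do not apply to fixed points.

Klippel, Taggi and Wu [K+26] prove long-range order for reflection positive lattice models under a Green function condition. Closest to our upper bound is the Mermin–Wagner theorem of Taggi and Wu [TW], which shows that loop correlations tend to zero for dimer and permutation models on two-dimensional-like graphs. For Gaussian jumps we obtain a power rate, and we also bound cycle lengths. We know of no earlier algebraic lower bound for the present model.

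Several ideas are borrowed.

- Measuring long-range order by an overlap goes back to Penrose and Onsager [PO56]. As we understand it, a related overlap is used in the recent proof of condensation [Op26].
- Peres and Sly [PS14] showed how to hide an extra point in a Gaussian perturbed lattice of dimension at least three. Their random paths do not exist in the plane.
- Synchronization on grids is studied in [A+18] and applied to spin systems in dimension at least three in [GS22].
- Grouping vortices into neutral clusters is the idea of Fröhlich and Spencer [FS81]. Our procedure also resembles hierarchical decoders such as that of [BH13].
- The upper bound uses the complex rotation of McBryan and Spencer [MS77], and a relation between magnetization and long cycles in the spirit of Tóth [To93].

No theorem from these papers is needed below. The letters $c,C$ denote positive absolute constants, which may change from line to line.

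## 2. The integral representations for the permanent

For $x,m,z\in\mathbb R^2$ let
$$b(x,z)=\sqrt{4\alpha/\pi}\;e^{-2\alpha|x-z|^2},\qquad \varphi_m(z)=\frac{4\alpha}\pi e^{-4\alpha|z-m|^2}.$$
Then $\varphi_m$ is a probability density, and $b(x,z)b(y,z)=a(x,y)\varphi_{(x+y)/2}(z)$.

Let $U=(u_1,\dots,u_n)$ and $V=(v_1,\dots,v_n)$ be lists of lattice points, possibly with repetitions, and let $Z=(z_1,\dots,z_n)\in(\mathbb R^2)^n$. Put $A[U,V]=(a(u_i,v_j))$ and $B_U(Z)=(b(u_i,z_j))$.

**(2.1) Theorem.** *For $\sigma\in S_n$, let $\psi_\sigma$ be the density of $n$ independent points with densities $\varphi_{(u_i+v_{\sigma(i)})/2}$, listed in uniformly random order. Then*
$$\frac1{n!}\operatorname{per}B_U(Z)\operatorname{per}B_V(Z)=\sum_{\sigma\in S_n}\psi_\sigma(Z)\prod_{i=1}^na(u_i,v_{\sigma(i)}).$$
*In particular, the integral of the left side is $\operatorname{per}A[U,V]$.*

*Proof.* Expand both permanents. Group the terms by the permutation $\sigma$ for which $u_i$ and $v_{\sigma(i)}$ are matched to the same point of $Z$. ∎

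The Cauchy–Schwarz inequality now gives the first of the following bounds, a case of the inequality of [MN62]. The second holds because all entries are nonnegative:
$$(\operatorname{per}A[U,V])^2\le\operatorname{per}A[U,U]\,\operatorname{per}A[V,V],\qquad \operatorname{per}A_U\operatorname{per}A_{\Lambda\setminus U}\le\operatorname{per}A_\Lambda\quad(U\subset\Lambda).\tag{2.1.1}$$

Let $s=\sum_{z\in\mathbb Z^2}a(0,z)$. For $\alpha\le1$ we have $s\le C/\alpha$.

**(2.2) Corollary.** *For $x\in\Lambda$ we have $\operatorname{per}A_\Lambda\le s^2\operatorname{per}A_{\Lambda\setminus x}$.*

*Proof.* By row expansion and (2.1.1),
$$\operatorname{per}A_\Lambda=\sum_y a(x,y)\operatorname{per}A[\Lambda\setminus x,\Lambda\setminus y]\le s\sqrt{\operatorname{per}A_{\Lambda\setminus x}\operatorname{per}A_\Lambda}.\qquad∎$$

### (2.3) The spin representation

By Poisson summation, the Fourier series of $a(0,\cdot)$ has a positive minimum $s_0=s_0(\alpha)$. Hence the spectrum of every $A_\Lambda$ lies in $[s_0,s]$. Put $Q=A_\Lambda^{-1}$.

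Let $\zeta\in\mathbb C^\Lambda$ have independent centered Gaussian real and imaginary parts, each with covariance $A_\Lambda/2$. Wick's formula gives
$$\mathbf E\prod_i\zeta_{u_i}\bar\zeta_{v_i}=\operatorname{per}A[U,V],\qquad \mathbf E\prod_{x\in T}(\operatorname{Re}\zeta_x)^2=\sum_{\sigma}2^{-\operatorname{cyc}(\sigma)}\prod_{x\in T}a(x,\sigma(x)).\tag{2.3.1}$$
The last sum is over permutations of $T\subset\Lambda$, and $\operatorname{cyc}$ counts cycles.

Write $\zeta_x=|\zeta_x|e^{i\theta_x}$. For $h\ge0$, let $\langle\cdot\rangle_h$ be the average with respect to the probability density on $\mathbb C^\Lambda$ proportional to
$$\exp\Big\{-\sum_{x,y}Q_{xy}\bar\zeta_x\zeta_y+h\sum_x\cos2\theta_x\Big\}\prod_x|\zeta_x|^2 .$$

**(2.4) Lemma.** *For distinct $x,y\in\Lambda$ and $Y=\Lambda\setminus\{x,y\}$,*
$$\mathbf P_\Lambda\{x\sim y\}=\langle\cos2\theta_x\cos2\theta_y\rangle_0=\frac{\operatorname{per}A[(Y,x,x),(Y,y,y)]}{2\operatorname{per}A_\Lambda}.\tag{2.4.1}$$
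*Moreover, with the product taken over the cycles $\mathcal C$ of $\sigma$,*
$$\mathbf E_\Lambda\prod_{\mathcal C}\cosh(h|\mathcal C|)\le e^{h^2|\Lambda|/2}\Big\langle\exp\Big\{h\sum_x\cos2\theta_x\Big\}\Big\rangle_0 .\tag{2.4.2}$$

*Proof.* Give the cycles independent fair signs, and give each point the sign of its cycle. By (2.3.1), the probability that the set of positive points is $T$ equals
$$\Big\langle\prod_{x\in T}\cos^2\theta_x\prod_{x\notin T}\sin^2\theta_x\Big\rangle_0 .$$
So the signs can also be generated by sampling $\zeta$ from $\langle\cdot\rangle_0$ and then choosing independent signs with means $\cos2\theta_x$.

Computing the correlation of two signs in both ways gives the first equality in (2.4.1). Computing the Laplace transform of their sum in both ways gives (2.4.2), since $e^h\cos^2\theta+e^{-h}\sin^2\theta\le e^{h\cos2\theta+h^2/2}$ by Hoeffding's lemma.

Finally, $2\operatorname{Re}(\zeta_x^2)\operatorname{Re}(\zeta_y^2)=\operatorname{Re}(\zeta_x^2\bar\zeta_y^2+\zeta_x^2\zeta_y^2)$. The second term contributes zero by rotation invariance. Applying (2.3.1) to the first gives the other equality in (2.4.1). ∎

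### (2.5) The overlap

For nonnegative integrable functions put $H(f,g)=\int\sqrt{fg}$. This quantity is monotone in each argument, and the Cauchy–Schwarz inequality gives
$$H\Big(\sum_jf_j,\sum_jg_j\Big)\ge\sum_jH(f_j,g_j).\tag{2.5.1}$$
This lets us treat the mixture in Theorem 2.1 one product density at a time.

## 3. Main results

**(3.1) Theorem.** *There are absolute constants $\alpha_0,\gamma>0$ with the following property. Let $0<\alpha\le\alpha_0$ and $x\ne y$. Suppose that $\Lambda$ contains every lattice point within distance $\gamma(|x-y|+\alpha^{-1/2})$ of $x$. Then*
$$\mathbf P_\Lambda\{x\sim y\}\ \ge\ c\,\alpha^4\,|x-y|^{-\gamma\alpha}.$$

**(3.2) Theorem.** *For every $\alpha>0$ there is $\kappa=\kappa(\alpha)>0$ such that for all finite $\Lambda\subset\mathbb Z^2$, all distinct $x,y\in\Lambda$ and all $K\ge1$,*
$$\mathbf P_\Lambda\{x\sim y\}\le C|x-y|^{-\kappa}\qquad\text{and}\qquad\nu_\Lambda(K)\le CK^{-\kappa}.$$

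We may assume that $\gamma\alpha_0\le1$.

**(3.3) Corollary.** *Let $\Lambda_n=\{1,\dots,n\}^2$ and $0<\alpha\le\alpha_0$. There is $c_\alpha>0$ such that for all $K\ge1$,*
$$c_\alpha K^{-\gamma\alpha}\le\liminf_{n\to\infty}\nu_{\Lambda_n}(K)\le\limsup_{n\to\infty}\nu_{\Lambda_n}(K)\le CK^{-\kappa}.$$

*Proof.* Only the lower bound needs an argument. Fix $r\ge1$ and let $x$ be far from the boundary. By Theorem 3.1, the expected number of points of the cycle of $x$ within distance $r$ of $x$ is at least $\beta r^{2-\gamma\alpha}$, for some $\beta=\beta(\alpha)\in(0,1]$. This expectation is also at most $K+9r^2\,\mathbf P_{\Lambda_n}\{\ell_x>K\}$.

Take $r=2K/\beta$. Then $\beta r^{2-\gamma\alpha}\ge2K$, so $\mathbf P_{\Lambda_n}\{\ell_x>K\}\ge\beta r^{-\gamma\alpha}/18$. This applies to all but $o(n^2)$ points $x$. ∎

**(3.4) Example: large $\alpha$.** We recall the known contrasting bound. By (2.1.1), the probability that $\sigma$ contains a given cycle is at most the product of the weights of its jumps. Hence $\mathbf P_\Lambda\{\ell_x=k\}\le(s-1)^{k-1}$, which decays exponentially when $\alpha$ is so large that $s<2$. Together with Corollary 3.3, this establishes the phase transition.

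Theorem 3.2 is proved in Section 5. The longer proof of Theorem 3.1 is planned in Section 4 and carried out in Sections 6–9.

## 4. The plan of the proof of Theorem 3.1

Assume that $\alpha\le1$. Let $Y=\Lambda\setminus\{x,y\}$, and let $\sigma$ be a permutation of $Y$. Take independent points with densities $\varphi_{(w+\sigma(w))/2}$, $w\in Y$, and two more with density $\varphi_x$. Let $\psi^x_\sigma$ be their joint density when listed in uniformly random order. Define $\psi_\sigma^y$ in the same way.

**(4.1) Lemma.** *We have $\mathbf P_\Lambda\{x\sim y\}\ge c\alpha^4\,\mathbf E_YH(\psi^x_\sigma,\psi^y_\sigma)$.*

Next we need the midpoints to be dense. Put $W=\lceil\alpha^{-1/2}\rceil$ and $N=W^2$, so that $1\le\alpha N\le4$. The *cell* $v\in\mathbb Z^2$ is the square $Wv+[0,W)^2$. It contains $N$ lattice points.

**(4.2) Lemma.** *There is an absolute constant $T$ with the following property. Call a cell* bad *if at least $N/2$ of its points $w\in Y$ satisfy $|\sigma(w)-w|>TW$. Then for every finite $Y\subset\mathbb Z^2$ and every finite set $S$ of cells,*
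$$\mathbf P_Y\{\text{all cells of }S\text{ are bad}\}\le e^{-N|S|}.$$

The last ingredient concerns the lattice $\mathbb Z^2$ of cells. We identify its edges and faces with their centers, and measure distances on it in the maximum norm $\|\cdot\|$. Each edge $e$ is directed rightwards or upwards, from $e^-$ to $e^+$. For a vertex function $\theta$ and an edge function $\xi$, put
$$(\nabla\theta)_e=\theta_{e^+}-\theta_{e^-},\qquad(\partial\xi)_v=\sum_{e^+=v}\xi_e-\sum_{e^-=v}\xi_e .$$
Then $\xi\cdot\nabla\theta=\partial\xi\cdot\theta$ for finitely supported $\xi$. We write $\mathrm e(t)=\exp\{2\pi it\}$.

**(4.3) Definition.** Random variables $\eta_e\in(-\frac12,\frac12)$, indexed by the edges, form an *$\epsilon$-noise* over a $\sigma$-field $\mathcal F$ if:

1. given $\mathcal F$, they are independent and have even densities;
2. $\mathbf E\prod_{e\in S}\eta_e^2\le\epsilon^{|S|}$ for every finite set $S$ of edges.

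**(4.4) Theorem.** *There are absolute constants $\epsilon_0,\gamma_0>0$ with the following property. Let $u,v$ be vertices with $r=\|u-v\|\ge1$. There is a Borel function $F$ of $\eta$ modulo $1$, depending only on the edges within distance $\gamma_0r$ of $u$, such that $|F|=1$ and*
$$F(\eta+\nabla\theta)=\mathrm e(2\theta_v-2\theta_u)\,F(\eta)\quad\text{for all }\theta.\tag{4.4.1}$$
*Moreover, for every $\epsilon$-noise with $\epsilon\le\epsilon_0$,*
$$\mathbf E\,\big|\mathbf E(F(\eta)\mid\mathcal F)\big|\ge\tfrac1{10}\,r^{-\gamma_0\epsilon}.$$

The two lemmas are proved in Section 6. Section 7 deduces Theorem 3.1 from these three statements, and Sections 8 and 9 prove Theorem 4.4.

## 5. Proof of Theorem 3.2

**(5.1) Lemma.** *For every $\alpha>0$ there is $t\in(0,\frac12]$ such that the following holds for every finite $\Lambda$. Let $x\in\Lambda$, $R\ge1$ and $0\le h\le R^{-3}$. Let $G$ be a Borel function of the angles $\theta_y$ with $|y-x|\ge R$, and suppose that $|G|\le1$. Then*
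$$|\langle e^{2i\theta_x}G\rangle_h|\le CR^{-t}.$$

*Proof.* First we bound the entries of $Q$. Choose $\mu>0$ with $\sum_za(0,z)(e^{\mu|z|}-1)\le s_0/2$. Fix $v$, and let $E$ be the diagonal matrix with entries $e^{\mu|u-v|}$, $u\in\Lambda$. Bounding row and column sums shows that $EA_\Lambda E^{-1}-A_\Lambda$ has operator norm at most $s_0/2$. So $EQE^{-1}$ has norm at most $2/s_0$, and
$$|Q_{uv}|\le(2/s_0)\,e^{-\mu|u-v|}.\tag{5.1.1}$$

For $u\in\mathbb R^2$ define
$$D_u=t^{-1}+|u-x|,\quad f_u=t\max\Big\{0,\ln\frac R{D_u}\Big\},\quad w_u=\min\Big\{\frac1{D_u},\frac R{D_u^2}\Big\},\quad g_u=t^{3/2}w_u^2 .$$
The function $\ln w$ is $2t$-Lipschitz, and the gradient of $f$ has length at most $tw\le t^2$. Thus, for $d=|u-v|$,
$$w_u/w_v\le e^{2td},\qquad|f_u-f_v|\le td,\qquad(f_u-f_v)^2\le\sqrt t\,d^2e^{4td}\sqrt{g_ug_v}.$$

Put $p=g_u+g_v$ and $q=f_u-f_v$, and write
$$e^p\cosh q-1=p+(e^p-1-p)+e^p(\cosh q-1).$$
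Divide by $\sqrt{g_ug_v}$. The three terms on the right become $2+O(t^2d^2e^{2td})$, $O(te^{2td})$ and $O(\sqrt t\,d^2e^{5td})$. Therefore
$$e^{g_u+g_v}\cosh(f_u-f_v)=1+(2+\beta_{uv})\sqrt{g_ug_v},\qquad|\beta_{uv}|\le C\sqrt t\,(1+d^2)e^{5td}.$$

By (5.1.1), the norm of the symmetric matrix $(Q_{uv}\beta_{uv})$ tends to zero with $t$, uniformly in $\Lambda,x,R$. The eigenvalues of $Q$ are at least $1/s$. Hence, for small $t=t(\alpha)$, the matrix
$$Q'_{uv}=Q_{uv}\,e^{g_u+g_v}\cosh(f_u-f_v)$$
is such that $Q'-Q$ is positive semidefinite.

Now write the numerator of $\langle e^{2i\theta_x}G\rangle_h$ in polar coordinates. The integrand is entire and periodic in every $\theta_u$ with $f_u\ne0$, because $G$ does not involve those angles. We may therefore replace each $\theta_u$ by $\theta_u+if_u$. We also substitute $e^{g_u}|\zeta_u|$ for $|\zeta_u|$, which multiplies $|\zeta_u|^3\,d|\zeta_u|$ by $e^{4g_u}$.

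The real part of the new quadratic form has matrix $Q'$. Taking absolute values and comparing with the denominator gives
$$|\langle e^{2i\theta_x}G\rangle_h|\le\exp\Big\{-2f_x+4\sum_ug_u+h\sum_u(\cosh2f_u-1)\Big\}.$$
The first term is at most $1-2t\ln R$. The second is at most $Ct^{3/2}(1+\ln R)$, and hence at most $t(1+\ln R)$ for small $t$. The third is at most $9hR^{2+2t}\le9$. ∎

*Proof of Theorem 3.2.* Apply Lemma 5.1 with $h=0$, $R=|x-y|$ and $G=\cos2\theta_y$. By (2.4.1), we get $\mathbf P_\Lambda\{x\sim y\}\le C|x-y|^{-t}$.

Next apply it with $0<h\le1$, $R=h^{-1/3}$ and $G=1$:
$$\frac d{dh}\ln\Big\langle\exp\Big\{h\sum_x\cos2\theta_x\Big\}\Big\rangle_0=\sum_x\langle\cos2\theta_x\rangle_h\le C|\Lambda|h^{t/3}.$$
Integrate in $h$, and use (2.4.2) and Jensen's inequality. This gives
$$\mathbf E_\Lambda\sum_{\mathcal C}\ln\cosh(h|\mathcal C|)\le C|\Lambda|h^{1+t/3}.$$
Take $h=1/K$. Since $\ln\cosh z\ge0.4z$ for $z\ge1$, the left side is at least $0.4h|\Lambda|\nu_\Lambda(K)$. The theorem follows with $\kappa=t/3$. ∎

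## 6. Proofs of Lemmas 4.1 and 4.2

*Proof of Lemma 4.1.* Let $U=(Y,x,x)$, $V=(Y,y,y)$ and $n=|\Lambda|$. Apply Theorem 2.1 to the pair $U,U$, and keep only the permutations that fix both copies of $x$. We obtain
$$\frac1{n!}(\operatorname{per}B_U)^2\ge\operatorname{per}A_Y\cdot\mathbf E_Y\psi^x_\sigma .$$
The same holds for $V$ and $y$. By Theorem 2.1 and (2.5.1),
$$\operatorname{per}A[U,V]\ge\operatorname{per}A_Y\cdot H(\mathbf E_Y\psi^x_\sigma,\mathbf E_Y\psi^y_\sigma)\ge\operatorname{per}A_Y\cdot\mathbf E_YH(\psi^x_\sigma,\psi^y_\sigma).$$
Corollary 2.2, used twice, gives $\operatorname{per}A_Y\ge s^{-4}\operatorname{per}A_\Lambda$. Now apply (2.4.1). ∎

*Proof of Lemma 4.2.* Put $t_v=Ne^{-\operatorname{dist}(v,S)}$ for each cell $v$. Then $\sum_vt_v\le CN|S|$. For two points of one cell we have $a\ge e^{-8}$. So a set $V$ with $k_v$ points in cell $v$ satisfies
$$\operatorname{per}A_V\ge\prod_vk_v!\,e^{-8k_v}\ge\prod_ve^{-t_v}(e^{-8}t_v)^{k_v}.\tag{6.1}$$

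Let $U\subset Y$ consist of $\lceil N/2\rceil$ points from each cell of $S$. Let $\tau:U\to Y$ be an injection with image $V$. By (2.1.1),
$$\mathbf P_Y\{\sigma|_U=\tau\}=\frac{\operatorname{per}A[Y\setminus U,Y\setminus V]}{\operatorname{per}A_Y}\prod_{w\in U}a(w,\tau w)\le\frac{\prod_{w\in U}a(w,\tau w)}{\sqrt{\operatorname{per}A_U\operatorname{per}A_V}}.$$
The cell of $\tau w$ is within distance $1+|\tau w-w|/W$ of $S$. Applying (6.1) to $U$ and to $V$, we bound the last expression by
$$e^{CN|S|}\prod_{w\in U}\frac1N\exp\Big\{-\frac{|\tau w-w|^2}{W^2}+\frac{|\tau w-w|}{2W}\Big\}.$$

Sum over the at most $2^{N|S|}$ sets $U$, and over all $\tau$ whose jumps all exceed $TW$. The probability in question is then at most $e^{CN|S|}\beta^{\lceil N/2\rceil|S|}$, where
$$\beta=W^{-2}\sum_{z\in\mathbb Z^2,\ |z|>TW}\exp\Big\{-\frac{|z|^2}{W^2}+\frac{|z|}{2W}\Big\}.$$
As $T\to\infty$, this sum tends to zero uniformly in $W\ge1$. A sufficiently large absolute $T$ therefore works. ∎

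## 7. Proof of Theorem 3.1

Let $u,v$ be the cells of $x,y$, and let $r=\|u-v\|\le|x-y|$. Let $\mathcal E$ be the set of edges within distance $\gamma_0r$ of $u$. If $\gamma$ is large enough, each cell at an end of one of these edges contains at least $N-2$ points of $Y$. Sample $\sigma$ from $\mathbf P_Y$.

### (7.1) From clouds to counts

Suppose that $e\in\mathcal E$ and the cell $e^-$ is not bad. By a fixed rule, assign to $e$ exactly $\lfloor N/8\rfloor$ points of that cell whose jumps are at most $TW$. Distinct edges can be given disjoint sets, since a cell serves at most two edges and $N/2-2\ge N/4$. If $e^-$ is bad, assign no points to $e$.

There is an absolute constant $\vartheta\in(0,1)$ with two properties. If $w$ is assigned to $e$, then $\varphi_{(w+\sigma(w))/2}$ is at least $\vartheta$ times the uniform density on the union of the cells $e^-$ and $e^+$. Also, $\varphi_x$ and $\varphi_y$ are at least $\vartheta$ times the uniform densities on the cells $u$ and $v$.

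So we may sample the cloud as follows. Each assigned point is independently declared *active* with probability $\vartheta$. An active point is uniform on its two cells. An inactive assigned point is drawn from the normalized remainder of its density, and an unassigned point keeps its density.

Let $\mathcal F$ be generated by $\sigma$ and the set of active points, and let $M_e$ be the number of active points of $e$. A binomial variable $M$ with parameters $n,\vartheta$ satisfies $\mathbf E(M+1)^{-1}\le1/(\vartheta(n+1))$. Hence, for $S\subset\mathcal E$, Lemma 4.2 gives
$$\mathbf E\prod_{e\in S}\frac1{M_e+1}\le\mathbf E\prod_{e\in S}\Big(\frac8{\vartheta N}+\mathbf 1\{e^-\text{ is bad}\}\Big)\le\Big(\frac8{\vartheta N}+e^{-N/2}\Big)^{|S|}\le(C\alpha)^{|S|}.\tag{7.1.1}$$

Let $\xi_e$ be the number of active points of $e$ that land in the cell $e^+$. Given $\mathcal F$, these variables are independent and binomial with parameters $M_e,\frac12$. Put $P(q)=\mathbf P(\partial\xi=q\mid\mathcal F)$.

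The vector of the numbers of active points in the cells equals $\partial\xi$ plus an $\mathcal F$-measurable vector. In $\psi_\sigma^x$, keep only the component, of weight $\vartheta^2$, in which both extra points are uniform on cell $u$, and count them as active. This adds $2\delta_u$ to the vector of counts. Do the same for $\psi^y_\sigma$ and cell $v$.

Given $\mathcal F$ and the resulting counts, the randomly ordered cloud has the same law in the two cases. By (2.5.1),
$$\mathbf E_YH(\psi^x_\sigma,\psi^y_\sigma)\ge\vartheta^2\,\mathbf E\,\Omega,\qquad\text{where }\ \Omega=\sum_q\sqrt{P(q)\,P(q+2\delta_v-2\delta_u)}.\tag{7.1.2}$$
If $u=v$, then $\Omega=1$ and Lemma 4.1 finishes the proof. Assume from now on that $r\ge1$.

### (7.2) From counts to phases

On the torus $(\mathbb R/\mathbb Z)^{\mathcal E}$ define
$$\Phi_q(\eta)=\sum_{k\in\mathbb Z^{\mathcal E}:\ \partial k=q}\sqrt{\mathbf P(\xi=k\mid\mathcal F)}\;\mathrm e(k\cdot\eta),\qquad\Phi=\sum_q\Phi_q .$$
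Then $\int|\Phi_q|^2=P(q)$, $\int|\Phi|^2=1$, and $\Phi_q(\eta+\nabla\theta)=\mathrm e(q\cdot\theta)\Phi_q(\eta)$.

Let $F$ be the function of Theorem 4.4. By (4.4.1) and translation invariance, $\int F\Phi_q\overline{\Phi_{q'}}$ vanishes unless $q'=q+2\delta_v-2\delta_u$. The Cauchy–Schwarz inequality therefore yields
$$\Big|\int F\,|\Phi|^2\Big|\le\Omega.\tag{7.2.1}$$

Given $\mathcal F$, sample $\eta\in(-\frac12,\frac12)^{\mathcal E}$ with density $|\Phi|^2$. This is a product of even densities. Fix an edge $e$, and write $M=M_e$ and $b_k=2^{-M}\binom Mk$. Comparing geometric and harmonic means, we get
$$\mathbf E(\cos2\pi\eta_e\mid\mathcal F)=\sum_{k=0}^M\sqrt{b_kb_{k+1}}\ge\sum_{k=0}^M2b_k\frac{M-k}{M+1}=\frac M{M+1}.$$
Since $\eta_e^2\le1-\cos2\pi\eta_e$, it follows that $\mathbf E(\eta_e^2\mid\mathcal F)\le1/(M_e+1)$.

By (7.1.1), the moment condition of Definition 4.3 holds on $\mathcal E$ with $\epsilon=C\alpha$. On the other edges, take independent variables uniform on $(-\sqrt\epsilon,\sqrt\epsilon)$. We obtain an $\epsilon$-noise over $\mathcal F$.

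For small $\alpha$, Theorem 4.4 and (7.2.1) give $\mathbf E\,\Omega\ge\frac1{10}r^{-C\alpha}$. Theorem 3.1 now follows from (7.1.2) and Lemma 4.1. ∎

## 8. Cancelling the vortices

For an edge function $\omega$ and a face $z$, let $d\omega(z)$ be the counterclockwise circulation of $\omega$ around $z$. For a finitely supported face function $\chi$, let $d^*\chi(e)$ be the value of $\chi$ to the left of $e$ minus its value to the right. Then
$$\chi\cdot d\omega=d^*\chi\cdot\omega,\qquad d\nabla\theta=0.$$
A set is *$R$-separated* if its pairwise distances exceed $R$.

Let $\eta$ be an $\epsilon$-noise. Put
$$L_0=e^{3600},\qquad p_0=256\epsilon,\qquad L_{k+1}=L_k^{3/2},\qquad p_{k+1}=p_k^{3/2}.$$
We take $\epsilon$ so small that $p_0\le L_0^{-1000}$. Then $p_k\le L_k^{-1000}$ for all $k$.

In the next statement, $c_k$ is the part that can be computed from the data, and $m_k$ records the vortices that survive $k$ rounds.

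**(8.1) Proposition.** *Put $\lambda_0=\eta$. There are real face functions $c_k$ and integer face functions $m_k$ for $k\ge0$, and integer edge functions $\lambda_k$ for $k\ge1$, with the following properties. All are fixed Borel functions of $\eta$, and almost surely they change sign when $\eta$ does. Moreover:*

1. *The function $c_k$ depends only on $d\eta$ modulo $1$, and $c_k=d\omega_k+m_k$, where $\omega_k=\lambda_0+\dots+\lambda_k$.*
2. *Each value of $c_k,m_k,\lambda_k$ depends only on $\eta$ within distance $L_k/10$. Also $|c_k|,|m_k|\le L_k^6$ and $|\lambda_k|\le L_k^8$.*
3. *For a finite $L_k$-separated set $S$ of faces, $\mathbf P\{m_k(z)\ne0\text{ for all }z\in S\}\le p_k^{|S|}$.*
4. *For a finite $L_k$-separated set $S$ of edges, $\mathbf E\prod_{e\in S}\lambda_k(e)^2\le p_k^{|S|/2}$.*
5. *For every edge $e$, $\mathbf E\lambda_k(e)^2\le C\epsilon L_k^{-4}$.*

We first record a consequence that is used inside the induction.

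**(8.2) Lemma.** *Suppose that $\lambda_j$ is odd in $\eta$ and satisfies (2) and (4). Put $v_j(e)=\mathbf E(\lambda_j(e)^2\mid\mathcal F)$. For a finitely supported edge function $h$ and a finite $L_j$-separated set $S$,*
$$\mathbf E\big((h\cdot\lambda_j)^2\mid\mathcal F\big)\le L_j^2\sum_eh_e^2v_j(e),\qquad\mathbf E\prod_{e\in S}v_j(e)\le p_j^{|S|/2}.\tag{8.2.1}$$
*If the supports of $h_1,\dots,h_n$ are at mutual distances greater than $L_j$, then*
$$\mathbf E\prod_{a=1}^n(h_a\cdot\lambda_j)^2\le\prod_{a=1}^nL_j^2p_j^{1/2}\|h_a\|_2^2.\tag{8.2.2}$$

*Proof.* Given $\mathcal F$, the variables $\lambda_j(e)$ have mean zero. Families of them at mutual distances greater than $L_j/5$ are conditionally independent. At most $L_j^2$ edges lie within that distance of a given edge, which gives the first bound in (8.2.1). The second follows from conditional independence and (4).

For (8.2.2), factor the conditional expectation and apply the first bound to each factor. Then expand the product and apply the second bound. ∎

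*Proof of Proposition 8.1.* Let $c_0$ be the representative of $d\eta$ modulo 1 in $[-\frac12,\frac12)$, and let $m_0=c_0-d\eta$. These are almost surely odd, because $\eta$ has densities.

If $m_0(z)\ne0$, then some edge of $z$ has $|\eta_e|\ge\frac18$. So the indicator of this event is at most $64\sum_{e\in z}\eta_e^2$. This gives (3) for $k=0$, and the other properties for $k=0$ are immediate. Suppose now that levels $0,\dots,k$ have been constructed.

**Step 1: the construction.** Let $J$ be the largest odd integer with $4^{J+1}\le L_k^{1/4}$, and put $\rho=4^{J+1}L_k$. Then
$$J\ge\tfrac16\ln L_k=600\,(3/2)^k,\qquad L_{k+1}\ge1000\rho .$$

For a face $z$ and $1\le l\le J$, put $r_l=4^lL_k$ and
$$\chi_{z,l}(z')=\min\Big\{1,\ \max\Big\{0,\ 2-\frac{\|z'-z\|}{r_l}\Big\}\Big\}.$$
The *reading* of the test $(z,l)$ is the integer nearest to
$$\chi_{z,l}\cdot c_k=\chi_{z,l}\cdot m_k+d^*\chi_{z,l}\cdot\omega_k,$$
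with ties rounded towards zero. Let $\mu(z)$ be the median of the $J$ readings at $z$.

Call $z$ a *leader* if $\mu(z)\ne0$ and $z$ is the lexicographically first maximizer of $|\mu|$ in the ball of radius $2\rho$ about $z$. Subtract $\mu(z)$ from both $c_k(z)$ and $m_k(z)$ at each leader. Call the resulting functions $c_{k+1}$ and $m'$.

Join two faces in the support of $m'$ if their distance is at most $2\rho$. Call a connected component *removable* if its diameter is at most $2\rho$ and $m'$ sums to zero on it.

Let $z_0$ be the lexicographically first face of a removable component. Connect each face $z$ of the component to $z_0$ by a dual path, first horizontal and then vertical. The path defines an edge function $\lambda^{z}$ with values $0,\pm1$ and $d\lambda^z=\delta_z-\delta_{z_0}$. Define
$$\lambda_{k+1}=\sum_zm'(z)\lambda^z,\qquad m_{k+1}=m'-d\lambda_{k+1},$$
where the sum runs over the faces of all removable components. Thus $m_{k+1}$ is $m'$ with its removable components erased.

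All these operations commute with a change of sign, and (1) is clear. The new values depend only on $c_k,m_k$ within distance $7\rho$. We also have
$$|c_{k+1}|,\ |m'|\le4\rho^2L_k^6\le L_{k+1}^6,\qquad|\lambda_{k+1}|\le(4\rho+1)^2L_{k+1}^6\le L_{k+1}^8 .$$
This proves (2).

**Step 2: noisy faces are rare.** Call the test $(z,l)$ *noisy* if $|d^*\chi_{z,l}\cdot\omega_k|\ge\frac12$. Call a face *noisy* if at least $J/4$ of its tests are noisy. We claim that, for a finite $2\rho$-separated set $S$ of faces,
$$\mathbf P\{\text{all faces of }S\text{ are noisy}\}\le p_k^{10|S|}.\tag{8.3}$$

Assume that $S$ is nonempty. The $J|S|$ functions $h=d^*\chi_{z,l}$ have $\|h\|_2^2\le40$, and their supports are at mutual distances greater than $L_k$.

Since $\sum_jL_j^{-1}<\frac12$, a noisy test satisfies $|h\cdot\lambda_j|\ge L_j^{-1}$ for some $j\le k$. By (8.2.2) and Markov's inequality, $n$ specified tests all satisfy this for a specified $j$ with probability at most
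$$(40L_j^4p_j^{1/2})^n\le p_j^{n/3}.$$

The numbers $a_j=\frac13(2/3)^j$ sum to 1, and $p_j^{a_j}=p_0^{1/3}$. If all faces of $S$ are noisy, then some level $j$ accounts for at least $a_jJ|S|/4$ tests. A union bound over $j$ and over sets of tests bounds the probability by
$$(k+1)\,2^{J|S|}\,p_0^{J|S|/36}\le p_0^{J|S|/60}\le p_k^{10|S|}.$$
This proves (8.3).

**Step 3: an isolated cluster is erased.** Fix a face $z$, and let $\Sigma$ be the part of the support of $m_k$ within distance $20\rho$ of $z$. Suppose that $\Sigma$ has diameter at most $L_k$, and that no face within $20\rho$ of $z$ is noisy. We claim that $m_{k+1}(z)=0$. If $\Sigma$ is empty, we claim also that $\lambda_{k+1}$ vanishes on the edges of $z$.

Let $q$ be the sum of $m_k$ over $\Sigma$, and let $z'$ be a face within $19\rho$ of $z$. The tests at $z'$ have radius at most $\rho/2$, so they see no part of $m_k$ outside $\Sigma$.

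The set $\Sigma$ meets at most one of the annuli $r_l\le\|\cdot-z'\|\le2r_l$. For every other $l$, the function $\chi_{z',l}$ is identically 0 or identically 1 on $\Sigma$. Such a test reads $0$ or $q$ unless it is noisy. Since $J-1-J/4>J/2$, we conclude that:

- $\mu(z')$ lies between $0$ and $q$;
- $\mu(z')=q$ if $z'\in\Sigma$;
- $\mu(z')=0$ if $z'$ lies outside the $\rho/2$-neighborhood $\Sigma'$ of $\Sigma$.

If $\Sigma$ is empty, then $m'$ vanishes within $19\rho$ of $z$, and both claims follow. If $m'(z)=0$, then $m_{k+1}(z)=0$.

In the remaining case, $z\in\Sigma'$. The set $\Sigma'$ has diameter at most $2\rho$. If $q=0$, there is no leader within $19\rho$ of $z$. If $q\ne0$, there is exactly one, namely the first maximizer of $|\mu|$ in $\Sigma'$, and its median equals $q$.

Either way, the restriction of $m'$ to the ball of radius $19\rho$ about $z$ is supported in $\Sigma'$ and sums to zero. Its support is therefore a removable component, and $m_{k+1}(z)=0$.

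**Step 4: the probability bounds.** By Step 3, the event $m_{k+1}(z)\ne0$ has a witness within $20\rho$ of $z$. The witness is either a noisy face, or a pair of faces in the support of $m_k$ at distance greater than $L_k$. There are at most $L_{k+1}^4$ possible witnesses.

Let $S$ be $L_{k+1}$-separated. Witnesses of different faces of $S$ are more than $2\rho$ apart. A specified system of $n_1$ witnesses of the first kind and $n_2$ of the second occurs with probability at most
$$\min\{p_k^{10n_1},\,p_k^{2n_2}\}\le p_k^{\frac53(n_1+n_2)}.$$
Since $L_{k+1}^4p_k^{5/3}\le p_{k+1}$, property (3) follows.

Likewise, $\lambda_{k+1}(e)\ne0$ requires a witness within $20\rho$ of a fixed face adjacent to $e$. Now the witness is a noisy face or a single face in the support of $m_k$, so there are at most $L_{k+1}^2$ choices. We have $\min\{p_k^{10n_1},p_k^{n_2}\}\le p_k^{\frac{10}{11}(n_1+n_2)}$. Using (2), we get
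$$\mathbf E\prod_{e\in S}\lambda_{k+1}(e)^2\le\big(L_{k+1}^{18}\,p_k^{10/11}\big)^{|S|}\le p_{k+1}^{|S|/2},$$
which is (4).

For a single edge, the same witnesses give $\mathbf E\lambda_1(e)^2\le L_1^{18}p_0$. This is (5) at level 1, since $L_1$ is an absolute constant. At levels $j\ge2$, property (5) follows from (4), because $p_j^{1/2}=p_j^{4/9}p_j^{1/18}\le p_0L_j^{-4}$. ∎

## 9. Proof of Theorem 4.4

### (9.1) The function $F$

Let $D(e)$ be the distance from the edge $e$ to $\{u,v\}$. Choose a vertex $w$ uniformly within distance $r$ of $u$. Follow lattice paths that stay within distance 2 of the segments from $u$ to $w$ and from $w$ to $v$. Regard the resulting walk as an integer edge function, and let $I$ be its mean.

To pass near an edge at distance $t\le Cr$ from its fixed end, a segment must lie in a cone of angle $O(1/t)$. Such a cone contains $O(r^2/t)$ of the possible vertices $w$. Hence
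$$\partial I=\delta_v-\delta_u,\qquad|I_e|\le\frac C{1+D(e)},\qquad I_e=0\ \text{ if }D(e)>Cr.$$

Fix one of these walks, $\Gamma$. Since $\partial(\Gamma-I)=0$, we have $\Gamma-I=d^*g$ for a face function $g$ supported within distance $Cr$ of $u$. Let $k$ be the largest index with $L_k\le L_0r$, and define
$$F(\eta)=\mathrm e(2\,\Gamma\cdot\eta-2\,g\cdot c_k).$$
By parts (1) and (2) of Proposition 8.1, this is a function of $\eta$ modulo 1. It satisfies (4.4.1) and depends only on edges within distance $Cr$ of $u$.

Suppose that $m_k$ vanishes on the support of $g$. Then $g\cdot c_k=(\Gamma-I)\cdot\omega_k$. As $\Gamma\cdot(\eta-\omega_k)$ is an integer, $F=\mathrm e(2I\cdot\omega_k)$. Since $L_k\ge r^{2/3}$, part (3) gives
$$\mathbf E\,|F-\mathrm e(2I\cdot\omega_k)|\le Cr^2p_k\le C\sqrt\epsilon/r.\tag{9.1.1}$$

Split the edges into shells $S_0=\{D<1\}$ and $S_l=\{2^{l-1}\le D<2^l\}$ for $l\ge1$. Then $|S_l|\le36\cdot4^l$, and $|I_e|\le C2^{-l}$ on $S_l$. Put
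$$X_l=4\pi\sum_{e\in S_l}I_e\,\omega_k(e),\qquad V_l=\mathbf E(X_l^2\mid\mathcal F),$$
$$\phi_l=\mathbf E\big(e^{i(X_0+\dots+X_{l-1})}\mid\mathcal F\big),\qquad\psi_l=\mathbf E(e^{iX_l}\mid\mathcal F).$$
By symmetry, $\phi_l$ and $\psi_l$ are real, and $\phi_0=1$. There is $n\le C(1+\ln r)$ such that $X_l=0$ for $l\ge n$. Our task is to bound $\phi_n$ from below.

By (8.2.1) and part (5) of Proposition 8.1,
$$\big(\mathbf E(h\cdot\lambda_j)^2\big)^{1/2}\le C\sqrt\epsilon\,L_j^{-1}\|h\|_2.\tag{9.1.2}$$
In particular, $\mathbf EV_l\le C\epsilon$.

**(9.2) Lemma.** *Let $\Delta_l=|\phi_{l+1}-\phi_l\psi_l|$. Then $\mathbf E\Delta_l\le C\sqrt\epsilon\,2^{-l/4}$.*

*Proof.* Put $b=2^{l/2}$. From $X_0,\dots,X_l$, delete the terms involving those $\lambda_j$ with $L_j>b$. From $X_l$, delete also the edges with $D(e)<2^{l-1}+b$.

What remains of $X_0+\dots+X_{l-1}$ is conditionally independent of what remains of $X_l$. So $\mathbf E\Delta_l$ is at most twice the sum of the $L^2$ norms of the two deleted parts. At most $Cb2^l$ edges were deleted from $S_l$. By (9.1.2), the sum of these norms is at most
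$$C\sqrt\epsilon\,\Big(\frac{\sqrt{l+1}}b+\sqrt{b\,2^{-l}}\Big)\le C\sqrt\epsilon\,2^{-l/4}.\qquad∎$$

**(9.3) Lemma.** *If $\epsilon_0$ is small enough, then $\mathbf P\{V_l\le\frac1{10}\text{ for all }l\}\ge\frac78$.*

*Proof.* Fix $j$, and put $\tau=p_j^{1/8}$ and $\beta_e=L_j^{-16}v_j(e)\in[0,1]$. Partition the edges into at most $3L_j^2$ classes, each $L_j$-separated. Let $B$ be the sum of $\beta_e$ over the edges of one class in $S_l$, and put $w=36\cdot4^l$. By (8.2.1),
$$\mathbf Ee^B\le\mathbf E\prod_e(1+2\beta_e)\le e^{2\tau^4w}.$$
Markov's inequality for $e^B-1$ gives
$$\mathbf P\{B>\tau w\}\le\frac{e^{2\tau^4w}-1}{e^{\tau w}-1}\le2\tau^3e^{-\tau w/4},$$
where we used $te^{t/2}\le e^t-1\le te^t$ for $t\ge0$.

The sum of these bounds over $l$ is at most $8\tau^2$. So, outside an event of probability at most $\sum_j24L_j^2p_j^{1/4}$, we have
$$\sum_{e\in S_l}v_j(e)\le CL_j^{18}p_j^{1/8}\,4^l\quad\text{for all }j,l.$$
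Then (8.2.1) and Minkowski's inequality give $\sqrt{V_l}\le C\sum_jL_j^{10}p_j^{1/16}$ for every $l$. Both series in $j$ tend to zero with $\epsilon$. ∎

*Proof of Theorem 4.4.* Consider the $\mathcal F$-measurable event on which
$$\max_lV_l\le\frac1{10},\qquad\sum_l2^{(l+1)/6}\Delta_l\le\frac12,\qquad\sum_{l<n}V_l\le C\epsilon(1+\ln r).$$
By Lemmas 9.2 and 9.3 and Markov's inequality, it has probability at least $\frac12$ when $\epsilon_0$ is small and $C$ is large.

On this event, $\psi_l\ge1-V_l/2\ge e^{-V_l}\ge2^{-1/6}$. Put $\Pi_l=\psi_0\cdots\psi_{l-1}$. Then
$$\frac{\phi_{l+1}}{\Pi_{l+1}}\ge\frac{\phi_l}{\Pi_l}-2^{(l+1)/6}\Delta_l .$$
Summing over $l<n$ gives
$$\phi_n\ge\tfrac12\Pi_n\ge\tfrac12e^{-C\epsilon}r^{-C\epsilon}.$$
Together with (9.1.1), this yields
$$\mathbf E\,|\mathbf E(F\mid\mathcal F)|\ge\tfrac14e^{-C\epsilon}r^{-C\epsilon}-C\sqrt\epsilon/r\ge\tfrac1{10}r^{-C\epsilon}$$
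for small $\epsilon_0$. ∎
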